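\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EX}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
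\numberwithin{equation}{section}

\begin{document}

\title{Exponential mixing at high Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a passive scalar on the two- or three-dimensional torus, transported by the Navier--Stokes equations with non-degenerate additive noise. We show that it is mixed at an exponential rate that is bounded below by an explicit power of the viscosity, uniformly in the diffusivity. The same power bounds the Lagrangian Lyapunov exponent and the rate of enhanced dissipation, so that viscosity and diffusivity can be sent to zero together. In two dimensions a power of the viscosity must be lost, and we find the sharp rate when the noise acts on the lowest Fourier shell, in which case the velocity is a random cellular flow. The proof combines a positive commutator estimate for the two-point equation with a short-time coupling. It uses neither ergodicity nor global regularity of the velocity.
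\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Dye released into a stirred liquid is drawn into sheets and threads long before molecular diffusion has a visible effect. Once the threads are thin enough, diffusion erases them. The time needed to homogenise the dye is therefore set mainly by the flow, and hardly at all by the diffusivity.

Flows in nature and in industry usually have a large Reynolds number, and one wants to know how the mixing time depends on it. Faster motion need not help. A turbulent flow can organise itself into long-lived vortices, which exchange little material with their surroundings. The existing rigorous theory treats the Reynolds number as fixed, and it does not exclude mixing times that grow exponentially with it, or faster.

The concentration $\theta$ of the dye is modelled by the \emph{passive scalar equation}
\begin{equation}\label{AD}
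\partial_t\theta+u\cdot\nabla\theta=\kappa\Delta\theta ,
\end{equation}
which we pose on $\T^d=\mathbb R^d/(2\pi\Z)^d$, $d\in\{2,3\}$, with diffusivity $\kappa\in[0,1]$. All scalars have zero mean. We write $S_{r,t}$ for the solution operator from time $r$ to time $t$, and $S_t=S_{0,t}$.

The velocity solves the stochastic Navier--Stokes equations with viscosity $\nu\in(0,1]$,
\begin{equation}\label{NS}
\mathrm du+\big(\nu Au+B(u,u)\big)\dd t=g\dd t+Q\dd W ,
\end{equation}
in the space $H$ of mean-zero, divergence-free $L^2$ fields. Here $A=-\Delta$, and $B(u,v)$ is the Leray projection of $u\cdot\nabla v$. The noise is $QW=\sum_m q_m\mathsf e_mW^m$, where $(\mathsf e_m)$ is a real orthonormal Fourier basis of $H$ with wave vectors $k_m$, and the $W^m$ are independent Brownian motions. Unless we say otherwise, we assume that
\begin{equation}\label{noise}
\sigma|k_m|^{-\alpha}\le q_m\le|k_m|^{-\alpha},\qquad \|g\|_{\dot H^\alpha}\le1,
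\end{equation}
for some $\alpha\ge5$ and $\sigma\in(0,1]$. This allows a deterministic or random large-scale force of unit size, together with an arbitrarily weak background noise.

Let $P_N$ be the projection onto wave numbers $|k|\le N$, where $N\ge1$, and set $H_N=P_NH$. The Galerkin approximations solve
\begin{equation}\label{Gal}
\mathrm du^N+\big(\nu Au^N+P_NB(u^N,u^N)\big)\dd t=P_Ng\dd t+P_NQ\dd W .
\end{equation}
We always take their initial data independent of $W$, with $\EX\|u^N(0)\|_{L^2}^2\le E_0<\infty$. A \emph{Galerkin solution} of \eqref{NS} is any limit in law of a sequence $u^{N_j}$, $N_j\to\infty$, in $L^2_{\rm loc}([0,\infty);H)$. This is the classical construction of martingale solutions of Leray class \cite{FG}. It applies to any initial datum of finite energy, and it yields stationary solutions with $E_0\lesssim\nu^{-2}$. For $d=2$ it produces the unique solution of \eqref{NS}.

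Our first result bounds the mixing rate from below by a power of the viscosity.

\begin{theorem}[Mixing]\label{Tmix}
There are constants $c,C>0$, depending only on $d$ and $\alpha$, with the following property. Let $u$ be a Galerkin solution of \eqref{NS}, let $\kappa\in[0,1]$, and set
\[
\lambda=c\,\sigma^2\nu^{p},\qquad p=32\alpha-58,\qquad K=1+\nu^2E_0 .
\]
Then, for all $t\ge0$ and all mean-zero $\theta_0\in L^2$,
\begin{equation}\label{annealed}
\EX\|\theta(t)\|_{\dot H^{-1}}^2\le CKe^{-\lambda t}\|\theta_0\|_{L^2}^2,
\qquad
\EX\|S_t\|_{\dot H^1\to\dot H^{-1}}\le CKe^{-\lambda t}.
\end{equation}
There is a random constant $D$ with $\EX D^6\le CK/(\nu\lambda)$ such that, almost surely,
\begin{equation}\label{quenched}
\|\theta(t)\|_{\dot H^{-1}}\le De^{-\lambda t}\|\theta_0\|_{\dot H^1}\qquad\text{for all $t\ge0$ and $\theta_0\in\dot H^1$.}
\end{equation}
Finally, almost surely, the Lagrangian flow $\Phi_t$ of $u$ satisfies
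\begin{equation}\label{lyap}
\liminf_{n\to\infty}\frac1n\log|\nabla\Phi_n(x)|\ge\lambda\qquad\text{for almost every }x .
\end{equation}
\end{theorem}

For $d=3$, the flow in \eqref{lyap} is that of DiPerna and Lions \cite{DL}, and $\nabla\Phi_n$ is its approximate differential \cite{CDL}.

Lagrangian chaos, almost sure exponential mixing and enhanced dissipation for \eqref{NS} were established by Bedrossian, Blumenthal and Punshon-Smith \cite{BBPS1,BBPS2,BBPS3}. They assume power-law noise as in \eqref{noise}, and they add hyperviscosity when $d=3$. Their method builds on the theory of stochastic flows \cite{BS,DKK}. Cooperman and Rowan \cite{CR} reached finitely many forced modes in two dimensions. Mixing without loss of derivatives, and its stability under perturbations, are studied in \cite{BFPS,DeD,ACF}. The Navier--Stokes results among these concern a fixed viscosity. They rest on Furstenberg's criterion, compactness and Harris' theorem, and they give no rate in terms of $\nu$. The simultaneous limit $\nu,\kappa\to0$ is explicitly left open in \cite{BBPS4}.

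Quantitative rates are known for kinematic models, such as transport noise \cite{LTZ} and randomised shear maps \cite{LS,BC}. Our starting point is the work of Navarro-Fern\'andez and Seis \cite{NFS} on a cellular flow whose centre performs a Brownian motion. They treat the two-point equation by Villani's hypocoercivity method \cite{Vil}, and they ask whether such an Eulerian approach can handle velocity fields that are not explicit.

We also work with the two-point equation and with commutators. The reason we obtain a polynomial rate is that we never wait for a rare event, such as a return of the velocity to a small set. We use only short time intervals on which the enstrophy has its typical size. On each of them the two-point function loses a definite fraction of its norm. In between we need only that this norm cannot grow, which holds however rough the velocity is.

Since all constants are explicit in $\nu$, we can let the viscosity and the diffusivity vanish together.

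\begin{theorem}[Enhanced dissipation]\label{Tdiss}
In the setting of Theorem \ref{Tmix}, let $\kappa>0$. There is a random constant $D'$ with $\EX D'\le CK$ such that, almost surely,
\[
\|\theta(t)\|_{L^2}\le\frac{D'}{\kappa}\,e^{-\lambda t}\|\theta_0\|_{L^2}\qquad\text{for all $t\ge0$ and all mean-zero $\theta_0\in L^2$.}
\]
\end{theorem}

The dissipation time is thus at most of order $\sigma^{-2}\nu^{-p}\log(2/\kappa)$. For fixed $\sigma$, this is much shorter than the diffusive time $1/\kappa$ whenever $\nu\to0$ with $\kappa\le\nu^{p+1}$. Logarithmic dependence on $\kappa$ is the best one can have under an enstrophy bound \cite{Sei}.

Some relation between $\kappa$ and $\nu$ is needed here. In two dimensions, randomly forced turbulence does not enhance dissipation at all when $\kappa=\nu$.

\begin{theorem}[Slow mixing in two dimensions]\label{Tslow}
Let $d=2$ and $g=0$. In place of \eqref{noise}, assume only that $b_0=\sum q_m^2$ is positive and that $b_1=\sum|k_m|^2q_m^2$ is finite. Let $u$ be a stationary solution of \eqref{NS}, and let $\kappa=\nu$. There is $c>0$, depending only on $b_1/b_0$, such that
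\[
\EX\|S_t\|_{L^2\to L^2}\ge\EX\|S_t\|_{\dot H^1\to\dot H^{-1}}\ge c\qquad\text{for all }t\le c/\nu .
\]
\end{theorem}

Consider, for instance, the stationary solution with $d=2$, $g=0$ and $q_m=|k_m|^{-\alpha}$. Fix a small $\eta>0$, and let $t_{\rm mix}(\nu,\kappa)$ be the first time at which $\EX\|S_t\|_{\dot H^1\to\dot H^{-1}}\le\eta$. Theorems \ref{Tmix} and \ref{Tslow} give
\[
\nu^{-1}\lesssim_\eta\sup_{\kappa\in[0,1]}t_{\rm mix}(\nu,\kappa)\lesssim_\eta\nu^{-p}.
\]
So the mixing time is polynomial in the Reynolds number, from above and from below.

For finite-dimensional models we reach the exponent $1$. The smallest of them is of particular interest. If $d=2$, then $B(u,u)=0$ for $u\in H_1$. The Galerkin approximation with $N=1$ and $g=0$ is then an exact solution of \eqref{NS} with the noise $P_1QW$. It has the form
\begin{equation}\label{cell}
u(t,x)=\big(a_2(t)\sin(x_2-Y_2(t)),\ a_1(t)\sin(x_1-Y_1(t))\big),
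\end{equation}
a cellular flow with random centre and random amplitudes.

\begin{theorem}[Finite-dimensional flows and a sharp rate]\label{Tcell}
Let $g=0$.
\begin{enumerate}
\item[(a)] For fixed $N$, the conclusions of Theorems \ref{Tmix} and \ref{Tdiss} hold for $u=u^N$ with $\lambda=c\,\sigma^2\nu$ and $K=1+\nu E_0$. The constants now depend on $N$ as well.
\item[(b)] Let $u$ be the stationary flow \eqref{cell} with $q_m=1$ for $|k_m|=1$. Let $\Pi$ be the projection of scalars onto the modes $|k|=1$. There are absolute constants $c,C>0$ such that, for all $\nu\in(0,1]$, $\kappa\in[0,1]$ and $t\ge0$,
\[
\frac1{24}\,e^{-2(\nu+\kappa)t}\|\Pi\theta_0\|_{L^2}^2\le\EX\|\theta(t)\|_{\dot H^{-1}}^2\le Ce^{-c(\nu+\kappa)t}\|\theta_0\|_{L^2}^2 .
\]
\end{enumerate}
\end{theorem}

In (b) the velocity has size $\nu^{-1/2}$, and yet the mixing rate is only of order $\nu+\kappa$.

\begin{remark}
We have not optimised $p$, and the gap between the exponents $1$ and $p$ for $d=2$ remains open. For $d=3$ one expects a rate that is bounded below independently of $\nu$, and we do not prove this. Theorems \ref{Tmix} and \ref{Tdiss} need noise on all modes. They make no claim about three-dimensional weak solutions that are not Galerkin limits.
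\end{remark}

We give the torus unit volume and write $e_k=e^{\ii k\cdot x}$. The coordinate vectors are $\be_1,\dots,\be_d$. The symbols $\|\cdot\|$ and $\la\cdot,\cdot\ra$ refer to $L^2$, and $\|\phi\|_r^2=\sum_k\max(1,|k|)^{2r}|\hat\phi(k)|^2$. The constants $c$, $C$ and those hidden in $\lesssim$ depend only on $d$ and $\alpha$, unless another dependence is stated.

\emph{Plan of the paper.} Section \ref{s:strategy} reduces the problem to a decay estimate for the two-point equation. Section \ref{s:twopoint} proves that estimate. In Section \ref{s:mixing} we deduce the four theorems. Appendix \ref{s:app} contains the short-time bounds for the velocity.

\section{Strategy: Decay of the two-point function}\label{s:strategy}

If $\theta$ solves \eqref{AD}, then $f(t,x,y)=\theta(t,x)\theta(t,y)$ solves the \emph{two-point equation}
\begin{equation}\label{two}
\partial_tf+u(t,x)\cdot\nabla_xf+u(t,y)\cdot\nabla_yf=\kappa(\Delta_x+\Delta_y)f .
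\end{equation}
We study it in the space $\Ha$ of complex $L^2$ functions on $\T^d\times\T^d$ that have zero mean in each of the two variables. The solution operator $\bS_{r,t}=S_{r,t}\otimes S_{r,t}$ is a contraction on $\Ha$, and it is unitary if $\kappa=0$. Any decay that is uniform in $\kappa$ must therefore come from cancellation in the expectation.

Let $\Prob_v$ and $\EX_v$ refer to the solution of \eqref{Gal} that starts from $v\in H_N$. Our main estimate is the following.

\begin{theorem}\label{T2}
Let $N\ge1$, $\kappa\ge0$, $v\in H_N$ and $t\ge0$.
\begin{enumerate}
\item[(a)] With $\mu=c\,\sigma^2\nu^{p}$, where $c$ does not depend on $N$,
\[
\|\EX_v\bS_t\|_{\Ha\to\Ha}\le2\big(1+\nu^2\|v\|^2\big)e^{-\mu t}.
\]
\item[(b)] If $g=0$, the same bound holds with $\mu=c_N\sigma^2\nu$ and the prefactor $2(1+\nu\|v\|^2)$.
\end{enumerate}
\end{theorem}

We explain the idea of the proof. The future of the flow depends on its past only through the present velocity. If two likely histories end at the same velocity but produce different two-point functions, then the future treats both in the same way. Averaging over them reduces the norm, by strict convexity of $\Ha$, and this loss is permanent.

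Two things must be quantified. First, the noise must be able to displace the fluid by a small shear and then restore the velocity exactly. On a short interval, the cost of doing so is polynomial in $\nu$. Second, a shear of size $\eps$, chosen from a fixed finite list, must move any given unit vector of $\Ha$ by a distance of order $\eps$. This has to hold at all frequencies, and it has to survive small errors in the shear. We obtain it from a positive commutator.

\begin{remark}[Origins of the argument]
The second property is a quantitative form of the absence of invariant measures in Furstenberg's criterion \cite{Fur}. Its link to a spectral gap on tensor products is familiar from the theory of non-amenable representations \cite{Bek}; compare also \cite{DeD}. Lattice operators like the one in Lemma \ref{Lpos} govern the mean spectrum for transport noise \cite{LTZ}. Coupling during periods of regularity is a standard tool in the ergodic theory of \eqref{NS} \cite{DPD,Oda}. The weighted norm in Lemma \ref{Liter} is modelled on \cite{HM}.
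\end{remark}

The passage from Theorem \ref{T2} to the scalar is contained in the next proposition. Its proof follows the usual pattern \cite{BBPS2,BBPS3,NFS}, with attention to the constants.

\begin{proposition}\label{Pscalar}
Let $u$ be a random continuous path in $H_N$. Suppose that, for some $K\ge1$ and $\mu\in(0,1]$,
\begin{equation}\label{hyp}
\|\EX\bS_{r,t}\|_{\Ha\to\Ha}\lesssim Ke^{-\mu(t-r)},\qquad\EX\|u(t)\|^2\lesssim K\nu^{-2}\qquad(0\le r\le t).
\end{equation}
Then \eqref{annealed}, \eqref{quenched} and the conclusion of Theorem \ref{Tdiss} hold with $\lambda=\mu/24$. The constants depend only on $d$ and on those in \eqref{hyp}.
\end{proposition}

\section{The two-point estimate}\label{s:twopoint}

Throughout this section $u$ solves \eqref{Gal}. For a measurable $F:H_N\to\Ha$ we define
\[
\cP_tF(v)=\EX_v\big[\bS_t^*F(u(t))\big].
\]
The Markov property gives $\cP_{t+r}=\cP_t\cP_r$. Since $\bS_t$ is a contraction,
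\begin{equation}\label{contr}
\|\cP_tF(v)\|\le\EX_v\|F(u(t))\| .
\end{equation}
For constant $F$ we have $\cP_tF(v)=(\EX_v\bS_t)^*F$. It is therefore enough to show that $\cP_t$ decays.

We use the family of $2d(d-1)\le12$ shears
\[
\cX=\{\cos(x_j)\be_i,\ \sin(x_j)\be_i:\ i\ne j\}\subset H_1
\]
and the profile $\varphi(t)=6t(\tau-t)/\tau^3$, which has unit integral over $[0,\tau]$. The small constant $c_0\in(0,1)$ below depends only on $d$. It is fixed in the proof of Proposition \ref{Pflex}.

\begin{definition}\label{Dflex}
Let $\tau>0$ and $0<\eps\le c_0$. A state $v\in H_N$ is \emph{$(\tau,\eps)$-flexible} if the following holds for every $X\in\cX$. Each Borel set $\cB\subset C([0,\tau];H_N)$ with $\Prob_v(\cB)\ge9/10$ contains two paths $u,\tilde u$ such that
\begin{equation}\label{pair}
u(\tau)=\tilde u(\tau),\qquad\int_0^\tau\|u\|_4\dd t\le c_0,\qquad\int_0^\tau\|\tilde u-u-\eps\varphi X\|_3\dd t\le c_0\eps .
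\end{equation}
\end{definition}

The proof of Theorem \ref{T2} has three parts. The first says that flexibility forces a loss of norm.

\begin{proposition}\label{Pflex}
There are $c_0,c_1\in(0,1)$, depending only on $d$, such that
\[
\|\cP_\tau F(v)\|\le1-c_1\eps^2
\]
whenever $v$ is $(\tau,\eps)$-flexible and $\sup\|F\|\le1$.
\end{proposition}

The second part provides flexible states. We set $s=\alpha-1\ge4$. Let $R\sim\nu^{-1}$, $T_0\sim\nu^7$ and $M\sim\nu^{3-4s}$ be the quantities of Lemma \ref{Lreg}. That lemma shows that a solution with $\|u(0)\|_1\le R$ satisfies $\|u(T_0)\|_s\le M$ with probability at least $1/2$.

\begin{lemma}\label{Lflex}
\begin{enumerate}
\item[(a)] Every $v$ with $\|v\|_s\le M$ is $(\tau,\eps)$-flexible, with
\[
\tau=c\,\nu M^{-2},\qquad\eps=c'\sigma\nu M^{-1}\tau^{3/2}.
\]
The constants $c,c'>0$ do not depend on $N$.
\item[(b)] Let $g=0$, let $\cE$ be a sufficiently large constant depending on $N$, and set $R'=4(\cE/\nu)^{1/2}$. Every $v$ with $\|v\|_1\le R'$ is $(\tau,\eps)$-flexible, with $\tau=c_N/R'$ and $\eps=c_N'\sigma\tau^{3/2}$.
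\end{enumerate}
\end{lemma}

The third part turns a contraction at states of moderate enstrophy into exponential decay.

\begin{lemma}\label{Liter}
Suppose that, for all $v\in H_N$,
\begin{equation}\label{energy}
\ddt\EX_v\|u\|^2+\nu\,\EX_v\|u\|_1^2\le\cE .
\end{equation}
Suppose also that $0<\delta\le\nu T\le1$, and that $\|\cP_TF(v)\|\le1-\delta$ whenever $\sup\|F\|\le1$ and $\|v\|_1^2\le16\cE/\nu$. Then, for all $v\in H_N$ and $t\ge0$,
\[
\|\cP_tF(v)\|\le2\Big(1+\frac{\nu}{\cE}\|v\|^2\Big)e^{-\delta t/(8T)}\sup\|F\| .
\]
\end{lemma}

\subsection{The commutators}

Call $m:\Z^d\to\mathbb C$ a \emph{symbol} if, for every $n\ge0$, its finite differences of order $n$ are $O((1+|k|)^{-n})$. Finitely supported functions are symbols. So are the restrictions of functions that are smooth away from the origin and homogeneous of degree zero.

Let $\cA$ be the linear span of the operators $e_k\mapsto m(k)e_{k+l}$, where $m$ is a symbol and $l\in\Z^d$. These operators are bounded on $L^2$ and on $H^1$, and $\cA$ is closed under taking adjoints.

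\begin{lemma}\label{Lcomm}
Let $a\in\cA$. For every vector field $w\in H^3$,
\[
\|[w\cdot\nabla,a]\|_{L^2\to L^2}\le C_a\|w\|_3 .
\]
If $w$ is a trigonometric polynomial, then $[w\cdot\nabla,a]\in\cA$.
\end{lemma}

\begin{proof}
It suffices to consider $ae_k=m(k)e_{k+l}$. For a single mode $w=\hat w\,e_q$,
\[
[w\cdot\nabla,a]e_k=\ii\Big(m(k)\,\hat w\cdot l-\big(m(k+q)-m(k)\big)\,\hat w\cdot k\Big)e_{k+l+q}.
\]
The coefficient is a symbol by the discrete Leibniz rule, which gives the second claim.

We also have $|k|\,|m(k+q)-m(k)|\le C_a|q|$. For $|q|\le|k|/2$ this follows by summing first differences along a monotone lattice path from $k$ to $k+q$. For larger $q$ it follows because $m$ is bounded. The commutator thus has norm at most $C_a(1+|q|)|\hat w|$. Summing over $q$ proves the first claim, since $\sum_q(1+|q|)^{-4}<\infty$ for $d\le3$.
\end{proof}

The next lemma plays the role of the cross terms in a hypocoercive functional. It requires a flux on the Fourier lattice whose divergence is uniformly positive.

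\begin{lemma}\label{Lpos}
There are operators $a_X\in\cA$, $X\in\cX$, such that $\sum_{X\in\cX}[X\cdot\nabla,a_X]$ is a Fourier multiplier whose values at all $k\ne0$ are real and at least $1$.
\end{lemma}

\begin{proof}
For $i\ne j$ and a real symbol $m_{ij}$, define $a_{ij}e_{k+\be_j}=\ii\,m_{ij}(k)e_k$. Put $a_X=a_{ij}$ for $X=\cos(x_j)\be_i$, and $a_X=\ii a_{ij}$ for $X=\sin(x_j)\be_i$. The sum in the statement then equals $\sum_{i\ne j}[e^{\ii x_j}\partial_i,a_{ij}]$. Since $e^{\ii x_j}\partial_ie_k=\ii k_ie_{k+\be_j}$, this is the multiplier
\[
\Gamma(k)=\sum_{i\ne j}k_i\big(m_{ij}(k)-m_{ij}(k-\be_j)\big).
\]

We first choose $m_{ij}(\xi)=\xi_i\xi_j(|\xi|^2+\xi_j^2)/|\xi|^4$, with $m_{ij}(0)=0$. Write $t_j=\xi_j^2/|\xi|^2$. Then
\[
\Gamma(k)=\sum_j\big(J_j(k)-J_j(k-\be_j)\big),\qquad J_j(\xi)=\sum_{i:\,i\ne j}\xi_im_{ij}(\xi)=\xi_j(1-t_j^2).
\]
We use $\xi_j\partial_jt_j=2t_j(1-t_j)$, $5t-4t^2\le\frac{25}{16}$ and $\sum_jt_j=1$ to find
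\[
\sum_j\partial_jJ_j=\sum_j\big(1-5t_j^2+4t_j^3\big)\ge d-\frac{25}{16}\ge\frac7{16}.
\]
The second derivatives of $J_j$ are $O(1/|\xi|)$. Hence $\Gamma(k)\ge1/4$ for all $k\ne0$ outside a finite set $\mathcal K\subset\Z^d\setminus\{0\}$.

It remains to correct the low modes. Let $\Lambda=1+\sup|\Gamma|$, and let $L\ge8\Lambda(1+\#\mathcal K)$ be an integer. For each $k^*\in\mathcal K$, choose $i$ with $k_i^*\ne0$, and choose $j\ne i$. Add to $m_{ij}$ the function that equals $\Lambda(1-n/L)/k_i^*$ at $k^*+n\be_j$ for $0\le n\le L$, and that vanishes elsewhere. This raises $\Gamma(k^*)$ by $\Lambda$, and it lowers any other value of $\Gamma$ by at most $\Lambda/L$. After all corrections, $\Gamma\ge1/8$ on $\Z^d\setminus\{0\}$. Multiplying the symbols by $8$ completes the proof.
\end{proof}

\subsection{Loss of norm at flexible states}

From now on, operators in $\cA$ act on the variable $x$ of a function $f(x,y)$.

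\begin{proof}[Proof of Proposition \ref{Pflex}]
All constants in this proof depend only on $d$. In particular, they are independent of $c_0\le1$.

\medskip\noindent\emph{Choice of two paths.}
Choose a unit vector $f_0\in\Ha$ with $\|\cP_\tau F(v)\|=\re\la f_0,\cP_\tau F(v)\ra$. For a path $u$, set
\[
Y(u)=1-\re\la\bS_\tau f_0,F(u(\tau))\ra\ge0 .
\]
Then $\|\cP_\tau F(v)\|=1-\EX_vY$. We must show that $\eta=10\,\EX_vY$ satisfies $\eta\gtrsim\eps^2$, and we may assume that $\eta\le1$.

By Lemma \ref{Lpos}, there is $X\in\cX$ such that $b=[X\cdot\nabla,a_X]$ satisfies
\begin{equation}\label{bpos}
\re\la bf_0,f_0\ra\ge\frac1{12}.
\end{equation}
By Markov's inequality, the set $\{Y\le\eta\}$ has probability at least $9/10$. It therefore contains paths $u,\tilde u$ that satisfy \eqref{pair} for this $X$. Let $f$ and $\tilde f$ be the corresponding solutions of \eqref{two} with datum $f_0$.

Both $f(\tau)$ and $\tilde f(\tau)$ lie in the unit ball. Their inner products with the \emph{same} vector $F(u(\tau))$ of the unit ball have real part at least $1-\eta$. So each of them lies within $\sqrt{2\eta}$ of that vector, and each has norm at least $1-\eta$. Together with the energy identity for \eqref{two}, this gives
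\begin{equation}\label{close}
\|f(\tau)-\tilde f(\tau)\|\le3\sqrt\eta,\qquad\kappa\int_0^\tau\big(\|\nabla_{x,y}f\|^2+\|\nabla_{x,y}\tilde f\|^2\big)\dd t\le2\eta .
\end{equation}

\medskip\noindent\emph{Lagrangian coordinates.}
Let $\Phi_t$ be the flow of $u$, and let $U_t\phi=\phi\circ\Phi_t^{-1}$. The operator $U_t$ is unitary on $L^2$. By \eqref{pair}, $U_t$ and its inverse are uniformly bounded on $H^1$. Put $w=\tilde u-u$. Then
\[
U_t^{-1}(w\cdot\nabla)U_t=\bar w\cdot\nabla,\qquad\bar w=\Phi_t^*w:=(\nabla\Phi_t)^{-1}\,w\circ\Phi_t .
\]
For any field $Z$, we have $\Phi_t^*Z=V(0)$, where $V$ solves $\partial_rV+u\cdot\nabla V=V\cdot\nabla u$ with $V(t)=Z$. The $H^3$ energy estimate for this equation reads $|\frac{\mathrm d}{\mathrm dr}\|V\|_3|\lesssim\|u\|_4\|V\|_3$. It gives $\|\Phi_t^*Z\|_3\lesssim\|Z\|_3$.

For $Z=X$, the difference $V-X$ solves the same equation with a source of size $O(\|u\|_4)$ in $H^3$. Hence $\|\Phi_t^*X-X\|_3\lesssim c_0$. With \eqref{pair}, we conclude that
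\begin{equation}\label{wbar}
\int_0^\tau\|\bar w-\eps\varphi X\|_3\dd t\lesssim c_0\eps,\qquad\int_0^\tau\|\bar w\|_3\dd t\lesssim\eps .
\end{equation}

\medskip\noindent\emph{Transported observables.}
For $a\in\cA$, let $a_t=U_taU_t^{-1}$, so that $\partial_ta_t=-[u\cdot\nabla,a_t]$. Define
\[
I_a(t)=\la a_tf(t),f(t)\ra,\qquad\tilde I_a(t)=\la a_t\tilde f(t),\tilde f(t)\ra .
\]
We differentiate $\tilde I_a$. Transport in $y$ is skew-adjoint and commutes with $a_t$, so it does not contribute. Transport in $x$ contributes the commutator $[\tilde u\cdot\nabla,a_t]$, which combines with $\partial_ta_t$ to give $[w\cdot\nabla,a_t]$.

The diffusive terms are bounded by $C_a\kappa\|\nabla_{x,y}\tilde f\|^2$. Indeed, $a_t$ and $a_t^*$ are uniformly bounded on $L^2$ and $H^1$, and $\|\tilde f\|\le\|\nabla_x\tilde f\|$ because $\tilde f$ has zero mean in $x$. Using \eqref{close}, we obtain for $0\le t\le\tau$
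\begin{equation}\label{obs}
\Big|\tilde I_a(t)-\la af_0,f_0\ra-\int_0^t\big\la[\bar w\cdot\nabla,a]\,U_r^{-1}\tilde f,\,U_r^{-1}\tilde f\big\ra\dd r\Big|\le C_a\eta .
\end{equation}
In the same way, $|I_a(t)-\la af_0,f_0\ra|\le C_a\eta$. (The computation is valid for smooth data. The estimates, written in terms of the dissipation, extend to $\Ha$ by density.)

\medskip\noindent\emph{Conclusion.}
We apply \eqref{obs} first to $b$, which belongs to $\cA$ by Lemma \ref{Lcomm}. That lemma, \eqref{bpos} and \eqref{wbar} give
\[
\re\tilde I_b(t)\ge\frac1{12}-C(\eps+\eta)\qquad(0\le t\le\tau).
\]
We then apply \eqref{obs} to $a=a_X$. Replacing $\bar w$ by $\eps\varphi X$ costs $O(c_0\eps)$, and so
\[
\re\big(\tilde I_a(\tau)-I_a(\tau)\big)\ge\eps\int_0^\tau\varphi\,\re\tilde I_b\dd t-C(c_0\eps+\eta)\ge\frac\eps{12}-C\eps(\eps+c_0)-C\eta .
\]
Since $\eps\le c_0$, we can fix $c_0$ so small that the right-hand side is at least $\eps/24-C\eta$. By \eqref{close}, the left-hand side is at most $C\sqrt\eta$. Hence $\eps\lesssim\sqrt\eta$, as claimed.
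\end{proof}

\subsection{Flexibility of the Navier--Stokes equations}

We use one consequence of Girsanov's theorem. Let $h$ be an adapted process in $H_N$ with $\int_0^\tau\|h\|^2\dd t\le1/25$ almost surely. Let $\tilde u$ be the solution of \eqref{Gal} from $v$ in which $W$ is replaced by $W+\int h\dd t$. Then $\tilde u$ has law $\Prob_v$ under a measure $\mathbb Q$ such that the entropy of $\Prob$ relative to $\mathbb Q$ is at most $1/50$. By Pinsker's inequality, $\Prob$ and $\mathbb Q$ differ by at most $1/10$ on any event. Therefore
\begin{equation}\label{girs}
\Prob_v(\cB)\ge\frac9{10}\quad\Longrightarrow\quad\Prob(u\in\cB\text{ and }\tilde u\in\cB)\ge\frac7{10}.
\end{equation}
To prove flexibility, it suffices to find such an $h$ for which \eqref{pair} holds with probability at least $1/2$.

\begin{proof}[Proof of Lemma \ref{Lflex}]
(a) Let $\tau=\vartheta\nu M^{-2}$, where $\vartheta$ is a small constant. Let $\varrho$ be the minimum of $\tau$ and the first time at which $\|u\|_s=4M$. By Lemma \ref{Lreg}(ii), there is an event $\Omega_0$ of probability at least $1/2$ on which $\varrho=\tau$.

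\medskip\noindent\emph{The perturbation.}
Set $\chi(t)=1-t/\tau$ and $\gamma=6\eps/\tau^2$. On $[0,\varrho]$, let $\zeta$ solve the ordinary differential equation
\[
\partial_t\zeta+\nu A\zeta+P_N\big[B(u,\zeta)+B(\zeta,u)+\chi B(\zeta,\zeta)\big]=\gamma X,\qquad\zeta(0)=0 .
\]
Write $\zeta=\gamma tX+\rho$. Then $\partial_t\rho+\nu A\rho=G$, where
\[
G=-\nu\gamma tX-P_N\big[B(u,\zeta)+B(\zeta,u)+\chi B(\zeta,\zeta)\big].
\]
For small $c'$ we have $\gamma\tau\le1\le M$. As long as $\|\rho\|_s\le\gamma\tau$, the product estimate \eqref{prod} gives $\|G\|_{s-1}\lesssim M\gamma\tau$. From the energy inequality
\[
\ddt\|\rho\|_s^2+\nu\|\rho\|_{s+1}^2\le\nu^{-1}\|G\|_{s-1}^2
\]
we deduce that
\begin{equation}\label{rho}
\sup\|\rho\|_s^2+\nu\int\|\rho\|_{s+1}^2\dd t\lesssim\nu^{-1}M^2\gamma^2\tau^3=\vartheta(\gamma\tau)^2 .
\end{equation}
For small $\vartheta$, a continuity argument shows that \eqref{rho} holds on all of $[0,\varrho]$.

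\medskip\noindent\emph{The cost.}
Let $w=\chi\zeta=\eps\varphi X+\chi\rho$. Then
\[
\partial_tw+\nu Aw+P_N\big[B(u+w,u+w)-B(u,u)\big]=\gamma\Big(1-\frac{2t}\tau\Big)X-\frac\rho\tau .
\]
Define $h$ on $[0,\varrho]$ by setting $Qh$ equal to the right-hand side, and let $h=0$ afterwards. By pathwise uniqueness, $\tilde u=u+w$ on $[0,\varrho]$.

Since $s+1=\alpha$, assumption \eqref{noise} gives $\|h\|\le\sigma^{-1}\|Qh\|_{s+1}$. Hence, by \eqref{rho},
\[
\int_0^\tau\|h\|^2\dd t\lesssim\sigma^{-2}\big(\gamma^2\tau+\nu^{-2}M^2\gamma^2\tau\big)\lesssim\frac{\eps^2M^2}{\sigma^2\nu^2\tau^3}=(c')^2 .
\]
For small $c'$, this integral is at most $1/25$, and $\eps\le c_0$.

\medskip\noindent\emph{Verification of \eqref{pair}.}
On $\Omega_0$ we have $\tilde u(\tau)=u(\tau)$, because $\chi(\tau)=0$. Moreover,
\[
\int_0^\tau\|u\|_4\dd t\le4M\tau\le4\vartheta,\qquad\int_0^\tau\|\chi\rho\|_3\dd t\lesssim\sqrt\vartheta\,\gamma\tau^2\lesssim\sqrt\vartheta\,\eps .
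\]
So \eqref{pair} holds on $\Omega_0$ when $\vartheta$ is small, and \eqref{girs} completes the proof.

\medskip
(b) In this part the constants depend on $N$, and all norms on $H_N$ are equivalent. For large $\cE$, the event $\Omega_0=\{\sup_{t\le1}\|P_NQW\|_1\le R'\}$ has probability at least $1/2$. On this event,
\[
\|u(t)\|_1\le2R'+C\int_0^t\big(\|u\|_1+\|u\|_1^2\big)\dd r .
\]
If $\tau=c_N/R'$ with $c_N$ small, it follows that $\|u\|_1\le3R'$ on $[0,\tau]$, and that $\int_0^\tau\|u\|_4\dd t\le c_0$.

Now take $w=\eps\varphi X$ itself. Until $\|u\|_1$ reaches $4R'$, set
\[
Qh=\partial_tw+\nu Aw+P_N\big[B(u+w,u+w)-B(u,u)\big],
\]
and let $h=0$ afterwards. Then $\|h\|\lesssim\eps/(\sigma\tau^2)$, and so $\int_0^\tau\|h\|^2\dd t\lesssim(c_N')^2$. On $\Omega_0$ we have $\tilde u=u+w$, and \eqref{pair} holds. We conclude by \eqref{girs}.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

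\begin{proof}[Proof of Lemma \ref{Liter}]
Fix $v$, and write
\[
V=\|v\|^2,\qquad V'=\EX_v\|u(2T)\|^2,\qquad\beta=\frac{\delta}{8T\cE}\le\frac\nu\cE .
\]
By \eqref{energy} and Poincar\'e's inequality,
\begin{equation}\label{VV}
\nu\int_0^{2T}\EX_v\|u\|_1^2\dd t\le V-V'+2T\cE,\qquad V'\le e^{-2\nu T}V+2T\cE .
\end{equation}

Suppose first that $\sup\|F\|\le1$. For $r\in[0,T]$ we have $\cP_{2T}=\cP_r\cP_T\cP_{T-r}$. The hypothesis, \eqref{contr} and Markov's inequality give
\[
\|\cP_{2T}F(v)\|\le1-\delta\,\Prob_v\Big(\|u(r)\|_1^2\le\frac{16\cE}\nu\Big)\le1-\delta+\frac{\delta\nu}{16\cE}\,\EX_v\|u(r)\|_1^2 .
\]
We average over $r\in[0,T]$ and use \eqref{VV} to obtain
\[
\|\cP_{2T}F(v)\|\le1-\delta+\frac\beta2\big(V-V'+2T\cE\big).
\]

Next, suppose only that $\|F\|\le1+\beta\|\cdot\|^2$. Split $F=F_1+F_2$ with $F_1=F/(1+\beta\|\cdot\|^2)$. Then $\|F_1\|\le1$ and $\|F_2\|\le\beta\|\cdot\|^2$. Apply the last estimate to $F_1$ and \eqref{contr} to $F_2$. This yields
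\begin{align*}
\|\cP_{2T}F(v)\|&\le1-\delta+\beta T\cE+\frac\beta2(V+V')\\
&\le1-\frac{3\delta}4+\frac{1+e^{-2\nu T}}2\,\beta V\le\Big(1-\frac\delta4\Big)(1+\beta V),
\end{align*}
where the last step uses $\delta\le\nu T\le1$.

For $2nT\le t<2(n+1)T$, write $\cP_t=\cP_{2T}^n\cP_{t-2nT}$ and iterate. If $\sup\|F\|\le1$, we get $\|\cP_tF(v)\|\le e^{-n\delta/4}(1+\beta V)$. This implies the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
(a) It\^o's formula and Young's inequality give \eqref{energy} with $\cE=C_0/\nu$, for every sufficiently large constant $C_0\ge1$. We take $C_0$ as in Lemma \ref{Lreg}, so that $16\cE/\nu=R^2$.

Let $\tau$ and $\eps$ be as in Lemma \ref{Lflex}(a), and let $T=T_0+\tau$. Then $T\sim\nu^7$ and $T\le1$. Suppose that $\|v\|_1\le R$ and $\sup\|F\|\le1$. By Lemma \ref{Lreg}(i), the state $u(T_0)$ is $(\tau,\eps)$-flexible with probability at least $1/2$. Proposition \ref{Pflex} and \eqref{contr} then give
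\[
\|\cP_TF(v)\|\le\EX_v\|\cP_\tau F(u(T_0))\|\le1-\delta,\qquad\delta=\frac{c_1\eps^2}2 .
\]
We have $\delta\le\nu\tau\le\nu T$, so Lemma \ref{Liter} applies. The resulting rate is
\[
\frac\delta{8T}\sim\frac{\sigma^2\nu^2M^{-2}\tau^3}{\nu^7}\sim\sigma^2\nu^{-2}M^{-8}\sim\sigma^2\nu^{32s-26}=\sigma^2\nu^{p}.
\]
Taking $F$ constant proves (a).

(b) For $g=0$, \eqref{energy} holds with a constant $\cE\ge1$ that does not depend on $\nu$. We choose it as in Lemma \ref{Lflex}(b), and we take $T=\tau\sim_N\nu^{1/2}$. Proposition \ref{Pflex} gives $\delta=c_1\eps^2\sim_N\sigma^2\tau^3$. Decreasing $\delta$ by a constant factor if necessary, we have $\delta\le\nu T$. Lemma \ref{Liter} now gives the rate $\delta/(8T)\sim_N\sigma^2\nu$.
\end{proof}

\section{Mixing and enhanced dissipation}\label{s:mixing}

We begin with the passage from the two-point function to the scalar.

\begin{proof}[Proof of Proposition \ref{Pscalar}]
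The operator $S_{r,t}$ commutes with complex conjugation. Hence
\begin{equation}\label{fourier}
\EX|\la S_{r,t}\theta_0,e_l\ra|^2=\big\la\EX\bS_{r,t}(\theta_0\otimes\bar\theta_0),\,e_l\otimes e_{-l}\big\ra .
\end{equation}
The functions $e_l\otimes e_{-l}$, $l\ne0$, are orthonormal in $\Ha$, and $\sum_{l\ne0}|l|^{-4}<\infty$. The inequalities of Cauchy--Schwarz and Bessel give
\[
\EX\|\theta(t)\|_{-1}^2\lesssim Ke^{-\mu t}\|\theta_0\|^2,
\]
which is the first estimate in \eqref{annealed}.

\medskip\noindent\emph{Operator norms.}
Let $n(r,t)=\|S_{r,t}\|_{\dot H^1\to\dot H^{-1}}$, and define
\[
G(r,t)=\sum_{k,l\ne0}|k|^{-6}|l|^{-6}|\la S_{r,t}e_k,e_l\ra|^2 .
\]
This is the squared Hilbert--Schmidt norm of $S_{r,t}:\dot H^3\to\dot H^{-3}$. Interpolation with $\|S_{r,t}\|_{L^2\to L^2}\le1$, together with \eqref{fourier}, gives
\begin{equation}\label{nG}
n(r,t)^6\le G(r,t),\qquad\EX G(r,t)\lesssim Ke^{-\mu(t-r)}.
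\end{equation}
The second estimate in \eqref{annealed} follows.

\medskip\noindent\emph{The almost sure estimate.}
Testing \eqref{AD} with $e_l$ shows that
\[
\ddt|\la S_te_k,e_l\ra|^2\le2|l|\,\|u\|\,|\la S_te_k,e_l\ra| .
\]
Thus $G=G(0,t)$ satisfies $\ddt G\lesssim\|u\|\,G^{1/2}$. Let $D=\sup_te^{\mu t/24}n(0,t)$. Then
\[
D^6\le\sup_te^{\mu t/4}G\lesssim1+\int_0^\infty e^{\mu t/4}\big(\mu G+\|u\|\,G^{1/2}\big)\dd t .
\]
By \eqref{hyp}, \eqref{nG} and the Cauchy--Schwarz inequality, $\EX D^6\lesssim K/(\nu\mu)$. This proves \eqref{quenched}.

\medskip\noindent\emph{Dissipation.}
Let $t\ge2$, and let $\theta_0$ and $\psi$ be mean-zero unit vectors in $L^2$. The energy identities for \eqref{AD} and for its adjoint give
\[
\int_0^1\|S_r\theta_0\|_1^2\dd r\le\frac1{2\kappa},\qquad\int_{t-1}^t\|S_{r',t}^*\psi\|_1^2\dd r'\le\frac1{2\kappa}.
\]
We average the identity $\la S_t\theta_0,\psi\ra=\la S_{r,r'}S_r\theta_0,S_{r',t}^*\psi\ra$ over $r\in[0,1]$ and $r'\in[t-1,t]$. This yields
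\[
\|S_t\|_{L^2\to L^2}\le\frac1{2\kappa}\Big(\int_0^1\!\!\int_{t-1}^tn(r,r')^2\dd r'\dd r\Big)^{1/2}.
\]
By \eqref{nG}, $\EX\|S_t\|_{L^2\to L^2}\lesssim K\kappa^{-1}e^{-\mu t/6}$. For $t\le2$ the same bound is trivial. The norm of $S_t$ does not increase with $t$, and so
\[
D':=\kappa\sup_te^{\mu t/24}\|S_t\|_{L^2\to L^2}\lesssim\kappa\sum_{j\ge0}e^{j/24}\|S_{j/\mu}\|_{L^2\to L^2}.
\]
Taking expectations gives $\EX D'\lesssim K$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{Tmix} and \ref{Tdiss}]
By \eqref{energy}, $\EX\|u^N(t)\|^2\le E_0+C\nu^{-2}$ for all $t$. Theorem \ref{T2}(a) and the Markov property then give \eqref{hyp} for $u^N$, uniformly in $N$. So Proposition \ref{Pscalar} applies to every $u^N$, with the same constants.

\medskip\noindent\emph{The limit.}
By Skorokhod's theorem, we may assume that $u^{N_j}\to u$ almost surely in $L^2_{\rm loc}([0,\infty);H)$. By \eqref{energy} and Fatou's lemma, $u\in L^2_{\rm loc}([0,\infty);\dot H^1)$ almost surely. For such a field, \eqref{AD} has a unique weak solution in $L^\infty_{\rm loc}([0,\infty);L^2)$. For $\kappa=0$ this is the theorem of DiPerna and Lions \cite{DL}. Their commutator argument also covers $\kappa>0$, because the Laplacian commutes with mollification.

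Let $S_t^j$ be the solution operator for $u^{N_j}$. The functions $S_t^j\theta_0$ are bounded in $L^2$, and each of their Fourier coefficients is equicontinuous on bounded time intervals. Every weak limit point solves \eqref{AD} with velocity $u$, because the velocities converge strongly. By uniqueness, $S_t^j\theta_0\rightharpoonup S_t\theta_0$ for every $t$ and every $\theta_0$.

The norms that appear in Proposition \ref{Pscalar}, and the suprema that define $D$ and $D'$, are lower semicontinuous under this convergence. Fatou's lemma therefore proves \eqref{annealed}, \eqref{quenched} and Theorem \ref{Tdiss}. Also $\bS_t^j\to\bS_t$ in the weak operator topology, so that
\begin{equation}\label{limit}
\|\EX\bS_t\|_{\Ha\to\Ha}\le2Ke^{-\mu t}.
\end{equation}

\medskip\noindent\emph{The Lyapunov exponent.}
Take $\kappa=0$. The flow $\Phi_t$ preserves volume, and $\theta(t)\circ\Phi_t=\theta_0$ \cite{DL}. It is approximately differentiable almost everywhere \cite{CDL}.

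Let $\psi_r$ be the indicator function of $\{|x-y|\le r\}$, and let $m_r$ be its mean. Then $\psi_r-m_r\in\Ha$, with norm at most $m_r^{1/2}$. For $L\ge1$ and small $r$, \eqref{limit} gives
\[
\frac1{m_r}\,\EX\la\bS_t\psi_r,\psi_{Lr}\ra\le m_{Lr}+2KL^{d/2}e^{-\mu t}.
\]
The left-hand side is the average, over $x$ and the noise, of the proportion of points $y\in B_r(x)$ with $|\Phi_t(y)-\Phi_t(x)|\le Lr$. This proportion tends to $1$ as $r\to0$ wherever $|\nabla\Phi_t(x)|<L$. By Fatou's lemma,
\[
(\Prob\otimes\mathrm{Leb})\big(|\nabla\Phi_t|<L\big)\le2KL^{d/2}e^{-\mu t}.
\]
Choose $t=n$ and $L=e^{\mu n/d}$. The Borel--Cantelli lemma proves \eqref{lyap}, since $\mu/d\ge\lambda$.
\end{proof}

We turn to the lower bounds on the mixing time. Both use the vorticity as a scalar that the flow fails to mix.

\begin{proof}[Proof of Theorem \ref{Tslow}]
The first inequality is immediate. The vorticity $\omega$ of a stationary solution has finite moments in $L^2$ and obeys the balance relations
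\[
\EX\|\omega\|^2=\frac{b_0}{2\nu},\qquad\EX\|\omega\|_1^2=\frac{b_1}{2\nu};
\]
see \cite[Chapters 2 and 5]{KS}. As observed there, interpolation gives $\EX\|\omega\|_{-1}^2\ge b_0^2/(2\nu b_1)$. By It\^o's formula, the drift of $\|\omega\|^4$ is at most $-4\nu\|\omega\|^4+6b_1\|\omega\|^2$. Hence $\EX\|\omega\|^4\le b_0b_1/\nu^2$.

Since $\kappa=\nu$, the difference $\rho(t)=\omega(t)-S_t\omega(0)$ solves \eqref{AD} with zero datum and with the curl of $Q\dd W$ as source. It\^o's formula gives $\EX\|\rho(t)\|^2\le b_1t$. For $t\le b_0^2/(8\nu b_1^2)$ it follows that
\[
\EX\|S_t\omega(0)\|_{-1}^2\ge\frac12\,\EX\|\omega(t)\|_{-1}^2-b_1t\ge\frac{b_0^2}{8\nu b_1}.
\]

Write $n=\|S_t\|_{\dot H^1\to\dot H^{-1}}\le1$. Then $\|S_t\omega(0)\|_{-1}^2\le n\,\|\omega(0)\|_1\|\omega(0)\|$. H\"older's inequality gives
\[
\frac{b_0^2}{8\nu b_1}\le(\EX n^4)^{1/4}\Big(\frac{b_1}{2\nu}\Big)^{1/2}\Big(\frac{b_0b_1}{\nu^2}\Big)^{1/4}.
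\]
Therefore $\EX n\ge\EX n^4\gtrsim(b_0/b_1)^7$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tcell}]
(a) Here $\EX\|u^N(t)\|^2\le E_0+C/\nu$. Theorem \ref{T2}(b) and the Markov property give \eqref{hyp} with $K=1+\nu E_0$. We apply Proposition \ref{Pscalar}, and we prove \eqref{lyap} as above.

(b) The four Fourier coefficients of $u$ are independent Ornstein--Uhlenbeck processes with variance $1/(2\nu)$. In particular $E_0=2/\nu$. The upper bound follows by combining (a) with the elementary estimate $\|\theta(t)\|\le e^{-\kappa t}\|\theta_0\|$.

For the lower bound we may take $\theta_0$ real. The vorticity satisfies $\Delta\omega=-\omega$ and $u\cdot\nabla\omega=0$. Consequently,
\[
\mathrm d\la\theta,\omega\ra=-(\nu+\kappa)\la\theta,\omega\ra\dd t+\mathrm d\mathcal M,
\]
where $\mathcal M$ is a square-integrable martingale. It follows that
\[
\EX\big[\la\theta(t),\omega(t)\ra\la\theta_0,\omega(0)\ra\big]=e^{-(\nu+\kappa)t}\,\EX\la\theta_0,\omega(0)\ra^2=e^{-(\nu+\kappa)t}\,\frac{\|\Pi\theta_0\|^2}{2\nu}.
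\]
The left-hand side is at most $\|\Pi\theta_0\|\,(\EX\|\Pi\theta(t)\|^2)^{1/2}(\EX\|\omega\|^4)^{1/2}$. Since $\EX\|\omega\|^4=24/(2\nu)^2$ and $\|\Pi\theta\|\le\|\theta\|_{-1}$, the claim follows.
\end{proof}

\appendix
\section{Short-time regularity}\label{s:app}

We record the local theory for \eqref{Gal}, keeping track of $\nu$. All bounds are uniform in $N$. Recall that $s=\alpha-1\ge4$. We use the product estimates
\begin{equation}\label{prod}
\|B(u,u)\|_{r-3/2}\lesssim\|u\|_1\|u\|_r\quad(1\le r\le s),\qquad\|B(u,v)\|_{s-1}\lesssim\|u\|_s\|v\|_s .
\end{equation}
The first follows from the fractional Leibniz rule for $u\otimes u$, with the embeddings $H^1\subset L^6$ and $H^{1/2}\subset L^3$. The second holds because $H^s$ is an algebra. We also use the smoothing estimate $\|e^{-\nu tA}\phi\|_{r+\gamma}\lesssim(\nu t)^{-\gamma/2}\|\phi\|_r$ for $0\le\gamma\le2$.

\begin{lemma}\label{Lreg}
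Let $C_0$ be a sufficiently large constant, and set $R=4\sqrt{C_0}/\nu$. There are $T_0=c\nu^7\le1/2$, $M=C\nu^{3-4s}\ge R$, and an event $\Omega_0$ of probability at least $1/2$, on which the following statements hold.
\begin{enumerate}
\item[(i)] If $\|u(0)\|_1\le R$, then $\|u(T_0)\|_s\le M$.
\item[(ii)] If $\|u(0)\|_s\le M$ and $\tau M^2/\nu$ is smaller than a suitable constant, then $\|u\|_s\le3M$ on $[0,\tau]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z(t)=\int_0^te^{-\nu(t-t')A}P_N(g\dd t'+Q\dd W)$. For a scalar Brownian motion $W^m$ and $a>0$,
\[
\int_0^te^{-a(t-t')}\dd W^m=e^{-at}W^m_t+a\int_0^te^{-a(t-t')}(W^m_t-W^m_{t'})\dd t' .
\]
For $t\le1$, this is bounded by $Ca^{-1/3}$ times the $C^{1/3}([0,1])$ seminorm of $W^m$. Taking $a=\nu|k_m|^2$ and using \eqref{noise}, we obtain
\[
\EX\sup_{t\le1}\|z(t)\|_s^2\lesssim1+\nu^{-2/3}\sum_{k\ne0}|k|^{-10/3}\lesssim\nu^{-2}.
\]
For large $C_0$, the event $\Omega_0=\{\sup_{t\le1}\|z\|_s\le R\}$ thus has probability at least $1/2$. From now on we work on $\Omega_0$, with the mild formulation
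\begin{equation}\label{mild}
u(t)=z(t)+e^{-\nu(t-t_0)A}\big(u(t_0)-z(t_0)\big)-\int_{t_0}^te^{-\nu(t-t')A}P_NB(u,u)\dd t' .
\end{equation}

(i) With $t_0=0$, \eqref{prod} and \eqref{mild} give
\[
\|u(t)\|_1\le2R+C\nu^{-3/4}t^{1/4}\sup_{[0,t]}\|u\|_1^2 .
\]
Choose $T_0=c\nu^7$ so that $\nu^{-3/4}T_0^{1/4}R$ is a small constant. By continuity, $\|u\|_1\le3R$ on $[0,T_0]$.

Let $n=\lceil4(s-1)\rceil$ and $\gamma=(s-1)/n\le1/4$. Suppose that $\|u\|_r\le M_r$ on $[t_0,T_0]$, where $1\le r\le s-\gamma$ and $M_r\ge R$. For $t_0+T_0/n\le t\le T_0$, \eqref{mild} gives
\[
\|u(t)\|_{r+\gamma}\lesssim R+(\nu T_0)^{-\gamma/2}M_r+RM_r\int_0^{T_0}(\nu t')^{-3/4-\gamma/2}\dd t'\lesssim(\nu T_0)^{-\gamma/2}M_r .
\]
After $n$ such steps, starting from $r=1$ and $t_0=0$, we arrive at
\[
\|u(T_0)\|_s\lesssim R\,(\nu T_0)^{-(s-1)/2}\lesssim\nu^{3-4s}.
\]

(ii) The second estimate in \eqref{prod} and \eqref{mild} give
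\[
\|u(t)\|_s\le2M+C(t/\nu)^{1/2}\sup_{[0,t]}\|u\|_s^2 .
\]
The claim follows by continuity.
\end{proof}

\end{document}
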